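\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\curl}{curl}
\newcommand{\step}[2]{\par\medskip\noindent{\it #1 step:} #2\par\smallskip\noindent}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\title{Optimal regularity in Frobenius' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how rough a field of $k$-planes in $\RR^n$, $2\le k<n$, may be for Frobenius' condition to produce integral manifolds. In the Sobolev scale the threshold is the rank. An involutive field of class $W^{1,p}$ with $p>k$ has an integral manifold through almost every point, with no assumption of continuity or of bounded divergence. Among the moduli of continuity of H\"older order larger than $1/2$, the threshold is Osgood's condition, under which an involutive field is tangent to a foliation. One counter-example shows that both results are optimal. For every non-Osgood modulus there is an involutive field with this modulus, of class $W^{1,k}$ and H\"older continuous of every order less than $1$, which has no integral manifold at all. In particular, Peano's existence theorem does not extend to rank two or more.
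\end{abstract}

\section{Introduction}

Frobenius' theorem decides when a field of $k$-planes in $\RR^n$ is tangent to a family of $k$-dimensional submanifolds. Write $n=k+m$ and $y=(x,z)\in\RR^k\times\RR^m$, and describe the planes as the graphs of $m\times k$ matrices $A(y)$ with columns $A_1,\dots,A_k$. The integral manifolds are then the graphs of the solutions of
\begin{equation}\label{pfaff}
\partial_iu(x)=A_i\big(x,u(x)\big),\qquad i=1,\dots,k.
\end{equation}
For smooth $A$, a solution passes through every point if and only if
\begin{equation}\label{frob}
F_{ij}(A):=\partial_iA_j-\partial_jA_i+(A_i\cdot\nabla_z)A_j-(A_j\cdot\nabla_z)A_i=0,\qquad 1\le i,j\le k.
\end{equation}
When $k=1$ this condition is empty, and the Cauchy--Lipschitz theorem has three classical extensions, due to Peano, to Osgood, and to DiPerna and Lions \cite{DL}. When $k\ge2$, condition \eqref{frob} still makes sense for bounded Sobolev fields and for H\"older fields of order larger than $1/2$. This leads to the problem solved here: for which Sobolev exponents, and for which moduli of continuity, does \eqref{frob} imply the existence of integral manifolds?

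The Lipschitz case is due to Simi\'c \cite{Sim} and Rampazzo \cite{Ram}. Hartman \cite{Har} and Luzzatto, T\"ureli and War \cite{LTW} treat continuous fields under further hypotheses on the exterior derivatives of the defining forms or of their approximations. The best result we know that uses only \eqref{frob} and a modulus of continuity is the following.

\begin{Thm}[Yao \cite{Yao}]\label{thm.yao}
An involutive plane field with modulus of continuity $s\ln(1/s)$ is tangent to a continuous foliation with leaves of class $C^1$.
\end{Thm}

In the Sobolev scale two special situations are understood. Mardare \cite{Mar} solved the systems \eqref{pfaff} which are linear in $u$, with coefficients in $L^p$, $p>k$. The second situation is that of vector fields with vanishing bracket and \emph{bounded divergence}, where one asks whether the DiPerna--Lions flows commute. After the works \cite{CT,RST,RZ}, Bianchini and Talamini \cite{BT} recently located the threshold for that question at $p=2$. A general Sobolev plane field comes with no bound on the divergence, so these flows are not available. To our knowledge, it has remained open whether such a field has integral manifolds, and also whether a H\"older continuous involutive field must have at least one, possibly non-unique, integral manifold.

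Our approach comes from the work of Briane and Milton \cite{BM}, who write a regular field $j$ of $\RR^3$ with $j\cdot\curl j=0$ in the form $e^w\nabla v$. They generate the leaves by two flows, which they switch one cell at a time on a fine grid. They obtain $w$ by integrating $j\times\curl j/|j|^2$ along the flows, and they identify the unboundedness of $w$ as the obstruction to a periodic solution. The factor $e^w$ measures the spacing of neighbouring leaves. Indeed, if $m=1$ and $u(x,\zeta)$ is a family of solutions of \eqref{pfaff}, then $e^w=\partial_\zeta u$ satisfies
\begin{equation}\label{spacing}
\nabla_xw=\partial_zA(x,u),\qquad\int|\partial_zA|^p\,dx\,dz=\int|\nabla_xw|^p\,e^w\,dx\,d\zeta .
\end{equation}
If $p>k$, Morrey's inequality suggests that $w$ is bounded on small pieces of most leaves. If $p\le k$, the spacing can be brought to zero near a point at an arbitrarily small cost, and a defect can be hidden where the leaves have collapsed.

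Following this idea we prove three results, for all $2\le k<n$.
\begin{itemize}
\item If $p>k$, an involutive field of class $W^{1,p}$ has an integral manifold of class $W^{2,p}$ through almost every point, and it is unique in a natural class (Theorem~\ref{thm.sob}). The exceptional set can be non-empty for every finite $p$ (Proposition~\ref{pro.point}).
\item Theorem~\ref{thm.yao} holds for every modulus $\mu$ of H\"older order larger than $1/2$ such that $\int_0^1ds/\mu(s)=\infty$ (Theorem~\ref{thm.osg}). The proof switches the flows on a grid, and uses only one $2\times2$ grid at each scale.
\item If $\int_0^1ds/\mu(s)<\infty$, there is an involutive field of class $C^\mu\cap W^{1,k}_\loc$ without any integral manifold (Theorem~\ref{thm.cex}).
\end{itemize}
Thus the exact conditions are $p>k$ and Osgood's condition.

Several tools are borrowed. For the first result we solve a determined system and then show that the remaining equations hold, in the spirit of Uhlenbeck's gauge fixing \cite{Uhl}. We also use Lipschitz truncation \cite{AF} and the maximal function inequality which Crippa and De Lellis \cite{CD} applied to flows. For the third result, monodromy around a set of codimension two is a known source of non-commuting flows \cite{Nel,RST,BT}. Here it is made compatible with continuity, and inserted on a dense set.

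Section~\ref{s.res} contains the two integrability theorems, and Section~\ref{s.cex} the counter-examples.

\subsubsection*{Notations}
\begin{itemize}
\item $B$ and $D$ are the open unit balls of $\RR^k$ and $\RR^m$. $B_R$ is the ball of $\RR^n$ with centre $0$ and radius $R$. Matrices carry the Euclidean norm.
\item $d$ is the exterior derivative in $x$. We view $A$ as an $\RR^m$-valued one-form in $x$, so that \eqref{pfaff} reads $du=A(x,u)$.
\item $f_\ep=f*\rho_\ep$, where $\rho\ge0$ is a radial mollifier supported in $B_1$.
\item A modulus is a continuous, concave, non-decreasing function $\mu$ on $[0,\infty)$ which vanishes only at $0$. The function $L(s):=\mu(s)/s$ is non-increasing. $C^\mu$ is the space of bounded functions with $|f(y)-f(y')|\le C\mu(|y-y'|)$.
\end{itemize}

\section{Results of integrability}\label{s.res}

A \emph{plane field} on an open set $\Omega\subset\RR^n$ is a Borel map $P$ from $\Omega$ into the orthogonal projections of rank $k$. We identify a projection with its range, and denote by $P_0$ the projection on $\RR^k\times\{0\}$. A plane which is a graph over $\RR^k$ has the \emph{slope} $A=P_{21}P_{11}^{-1}$, in block notation.

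\begin{Def}\label{def.inv}
A plane field $P\in W^{1,1}_\loc(\Omega)$ is \emph{involutive} if $(I-P)[Pe_i,Pe_j]=0$ almost everywhere, for all $i,j$. A plane field $P\in C^{0,\alpha}_\loc(\Omega)$ with $\alpha>1/2$ is \emph{involutive} if near each point, in suitable orthonormal coordinates, its slope satisfies $F(A_\ep)\to0$ in the sense of distributions. An \emph{integral manifold} is a non-empty $k$-dimensional $C^1$ submanifold $S$ such that $T_yS=P(y)$ for $\mathcal H^k$-almost every $y\in S$.
\end{Def}

The first condition involves only $P(y)$ and $\nabla P(y)$. As in the smooth case, it is therefore equivalent to \eqref{frob} at almost every point where the slope is defined. The second condition is the distributional involutivity of \cite{Yao}. The two agree when both apply, since then $F(A_\ep)\to F(A)$ in $L^1_\loc$. If $P$ is continuous, an integral manifold is tangent to $P$ at each of its points.

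\subsection{Integrability of Sobolev plane fields}

Let $P\in W^{1,p}_\loc(\Omega)$, $1<p<\infty$, be equal to its Lebesgue value wherever this exists. Set $r_y:=\frac12\min\big(1,{\rm dist}(y,\partial\Omega)\big)$ and
\[
g(y):=C_n\sup_{0<r<r_y}\fint_{B(y,r)}|\nabla P| .
\]
Then $g\in L^p_\loc(\Omega)$, and every point where $g$ is finite is a Lebesgue point of $P$. For a suitable constant $C_n\ge1$, each point of $\Omega$ has a neighbourhood in which (see \cite{Haj})
\begin{equation}\label{two}
|P(y)-P(y')|\le|y-y'|\,\big(g(y)+g(y')\big).
\end{equation}
We call an integral manifold $S$ \emph{regular} if $g\in L^p_\loc(S,\mathcal H^k)$.

\begin{Thm}\label{thm.sob}
Let $k<p<\infty$, and let $P\in W^{1,p}_\loc(\Omega)$ be an involutive plane field.
\begin{itemize}
\item[$i)$] Almost every point of $\Omega$ lies on a regular integral manifold of class $W^{2,p}$, hence of class $C^{1,1-k/p}$.
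\item[$ii)$] Two regular integral manifolds with a common point coincide near this point.
\item[$iii)$] If $p>n$, then for almost every $y$, all the integral manifolds through $y$ coincide near $y$.
\end{itemize}
\end{Thm}

\begin{Rem}
The proof gives more than isolated leaves. They come in families of positive measure whose spacing is bounded above and below, see \eqref{bilip}. This is the form taken here by the boundedness of $w$ in \eqref{spacing}.
\end{Rem}

We use the homotopy operator of Iwaniec and Lutoborski \cite[Section~4]{IL}. It is a linear operator $T$ from $l$-forms to $(l-1)$-forms on $B$, $l\ge1$, bounded from $L^q(B)$ into $W^{1,q}(B)$ for every $1<q<\infty$, and such that
\begin{equation}\label{homot}
\omega=dT\omega+Td\omega\qquad\text{for }\omega\in W^{1,q}(B).
\end{equation}
With $\gamma:=1-k/p$, Morrey's embedding gives a constant $C_1$ such that
\begin{equation}\label{morrey}
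\sup_B|T\omega|+[T\omega]_{C^{0,\gamma}(\overline B)}\le C_1\|\omega\|_{L^p(B)} .
\end{equation}

\noindent{\bf Proof of Theorem~\ref{thm.sob}.}
\step{First}{Reduction to a field of small energy.}
We shall find $R,\eta>0$, depending only on $n,k,p$, with the following property.

\smallskip\noindent{\it Claim.} Let $P\in W^{1,p}(B_R)$ be involutive. Let $G$ be a Borel function with $\|G\|_{L^p(B_R)}\le\eta$. Assume that, outside a null set, $G\ge|\nabla P|+|P-P_0|$ and \eqref{two} holds in $B_R$ with $G$ in place of $g$. Then there are a continuous map $u:\overline B\times\overline D\to\RR^m$ satisfying
\begin{equation}\label{bilip}
\tfrac12|\zeta-\zeta'|\le|u(x,\zeta)-u(x,\zeta')|\le\tfrac32|\zeta-\zeta'|,
\end{equation}
and a compact set $Z\subset D$ with $|Z|\ge|D|/2$, such that for $\zeta\in Z$ the graph of $u(\cdot,\zeta)$ over $B$ is an integral manifold of class $W^{2,p}$ in $B_R$, on which $G^p$ is integrable.

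\smallskip
By \eqref{bilip}, these graphs fill a Borel set of measure at least $2^{-m-1}|B||D|$. Let $\mathcal E$ be the set of points where $i)$ fails, and suppose that it has positive outer measure. Then $\mathcal E$ has outer density one at some Lebesgue point $y_0$ of both $P$ and $g^p$. After a rotation, $P(y_0)=P_0$. For small $r$ the Claim applies to $P(y_0+r\,\cdot)$, with
\[
G=r\,g(y_0+r\,\cdot)+|P(y_0+r\,\cdot)-P_0| .
\]
So a fixed proportion of $B(y_0,Rr)$ is filled by a Borel set disjoint from $\mathcal E$, a contradiction. Hence the Claim implies $i)$.

\step{Second}{A determined system for the mollified field.}
Fix a smooth compactly supported map $\Psi$ on the $n\times n$ matrices, such that $\Psi(Q)=Q_{21}Q_{11}^{-1}$ for $|Q-P_0|\le1/2$. Let $C_0$ bound $\Psi$ and its Lipschitz constant, and set $A:=\Psi(P)$. Then $F(A)=0$ almost everywhere in $\{|P-P_0|<1/2\}$. Averaging \eqref{two} over translations gives, for $\ep<1$ and all $y,y'\in B_{R-1}$,
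\begin{equation}\label{twoep}
|A_\ep(y)-A_\ep(y')|\le C_0|y-y'|\,\big(G_\ep(y)+G_\ep(y')\big).
\end{equation}
Put $M:=C_0C_1|B|^{1/p}$, $\lambda:=1/(2\sqrt m)$ and $R:=4+\sqrt m\,M$. Let $K$ be the set of maps $v:\overline B\times\overline D\to\RR^m$ whose components satisfy
\[
|v_l|\le M,\qquad|v_l(x,\zeta)-v_l(x',\zeta')|\le M|x-x'|^\gamma+\lambda|\zeta-\zeta'| .
\]
This set is convex, and compact for the uniform norm. For $v\in K$, the map $u:=\zeta+v$ satisfies \eqref{bilip}. Hence $\Phi(x,\zeta):=(x,u(x,\zeta))$, which takes its values in $\overline{B}_{R-2}$, satisfies
\begin{equation}\label{compr}
\int_{B\times D}\varphi\circ\Phi\le2^m\int_{B_{R-1}}\varphi\qquad\text{for every Borel function }\varphi\ge0 .
\end{equation}
Define
\[
H(\cdot,\zeta):=T\big[A_\ep(\cdot,u(\cdot,\zeta))\big],\qquad N(\zeta):=\big\|G_\ep(\cdot,u(\cdot,\zeta))\big\|_{L^p(B)} .
\]
By \eqref{morrey}, the maximum and the H\"older seminorm of $H(\cdot,\zeta)$ are at most $M$. By \eqref{morrey}, \eqref{bilip} and \eqref{twoep},
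\begin{equation}\label{Hlip}
|H(x,\zeta)-H(x,\zeta')|\le\tfrac32C_0C_1\big(N(\zeta)+N(\zeta')\big)|\zeta-\zeta'| .
\end{equation}
Let $\delta>0$ satisfy $\frac92C_0C_1\delta\le\lambda$. Two further smallness conditions, depending only on $n,k,p$, will be imposed on $\delta$ in the fourth step. Set
\[
(\mathcal Sv)_l(x,\zeta):=\min\Big\{M,\ \min_{\zeta'\in\overline D}\Big[H_l(x,\zeta')+\lambda|\zeta-\zeta'|+2M\Big(\frac{N(\zeta')}\delta-1\Big)_+\Big]\Big\}.
\]
Taking minima preserves the inequalities which define $K$, so $\mathcal S$ maps $K$ into $K$. It is continuous, because $A_\ep$ and $G_\ep$ are uniformly continuous on $\overline B_{R-2}$.

If $N(\zeta)\le\delta$, then $\mathcal Sv(\cdot,\zeta)=H(\cdot,\zeta)$. Indeed, the bracket equals $H_l(x,\zeta)\le M$ when $\zeta'=\zeta$. It is at least $H_l(x,\zeta)$ when $N(\zeta')\le2\delta$, by \eqref{Hlip}. It is at least $M$ when $N(\zeta')>2\delta$. Schauder's theorem thus gives $v^\ep\in K$ such that, with the obvious notation,
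\begin{equation}\label{fixep}
u^\ep(\cdot,\zeta)=\zeta+T\big[A_\ep(\cdot,u^\ep(\cdot,\zeta))\big]\qquad\text{whenever }N^\ep(\zeta)\le\delta .
\end{equation}

\step{Third}{Passage to the limit.}
Along a sequence $\ep\to0$, $v^\ep$ converges uniformly to some $v\in K$. From now on $u$ and $\Phi$ are associated with this limit. For $\varphi\in L^p(B_R)$ we have $\varphi_\ep\circ\Phi^\ep\to\varphi\circ\Phi$ in $L^p(B\times D)$, as one sees from \eqref{compr} by approximating $\varphi$ with continuous functions. Apply this to $A$ and $G$. Along a subsequence, the convergence holds in $L^p(B)$ for almost every $\zeta$. Hence \eqref{fixep} yields
\begin{equation}\label{fix}
u(\cdot,\zeta)=\zeta+T\big[A(\cdot,u(\cdot,\zeta))\big]
\end{equation}
for almost every $\zeta$ in the set
\[
Z_0:=\big\{\zeta\in D:\ \|G(\cdot,u(\cdot,\zeta))\|_{L^p(B)}<\delta\big\}.
\]
By \eqref{compr}, $|D\setminus Z_0|\le2^m(\eta/\delta)^p$. We choose $\eta$ so that this is at most $|D|/4$.

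\step{Fourth}{Use of Frobenius' condition.}
Fix $s\in(k,p)$, and define $q$ by $1/s=1/p+1/q$. Since $A$ is bounded, \eqref{fix} bounds $u(\cdot,\zeta)$ in $W^{1,q}(B)$ by a constant depending only on $n,k,p$.

By \eqref{compr}, a null set of $B_R$ meets almost every graph in a null set. Moreover, along a subsequence, the mollifications of $P$, $\nabla P$, $A$ and $\nabla A$ converge in $L^p(B)$ on almost every graph. By H\"older's inequality we can then pass to the limit in the chain rule for $P_\ep(\cdot,u)$ and $A_\ep(\cdot,u)$. So, for almost every $\zeta\in Z_0$, writing $u$ for $u(\cdot,\zeta)$, the functions $P(\cdot,u)$ and $\omega:=A(\cdot,u)$ belong to $W^{1,s}(B)$ and obey the chain rule.

In particular $\|P(\cdot,u)-P_0\|_{W^{1,s}(B)}\le C\delta$. As $s>k$, for small $\delta$ we get $|P-P_0|<1/2$ almost everywhere on the graph. There, $A$ is the slope of $P$ and $F(A)=0$. Put $\xi:=du-\omega$. The chain rule and \eqref{frob} give
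\begin{equation}\label{domega}
\partial_i\omega_j-\partial_j\omega_i=(\xi_i\cdot\nabla_z)A_j(\cdot,u)-(\xi_j\cdot\nabla_z)A_i(\cdot,u).
\end{equation}
By \eqref{fix} and \eqref{homot}, $\xi=-Td\omega$. Since $d\omega\in L^s(B)$, the form $\xi$ is bounded. Then \eqref{morrey}, \eqref{domega} and $|\nabla A|\le C_0G$ imply
\[
\|\xi\|_{L^\infty(B)}\le C_1\|d\omega\|_{L^p(B)}\le C\delta\,\|\xi\|_{L^\infty(B)} .
\]
For small $\delta$ this forces $\xi=0$, that is $du=A(\cdot,u)$. Now $du$ is bounded, so the chain rule gives $\omega\in W^{1,p}(B)$ and $u\in W^{2,p}(B)$. It remains to take for $Z$ a large compact subset of the set of these parameters $\zeta$. The Claim is proved.

\step{Fifth}{Uniqueness.}
Let $S,S'$ be regular integral manifolds through $y_0$. Average \eqref{two} over $y\in S\cap B(y_0,r)$ and $y'\in S'\cap B(y_0,r)$. The right-hand side is $O(r^{1-k/p})$, so $T_{y_0}S=T_{y_0}S'$. Near $y_0=(x_0,z_0)$, the two manifolds are therefore the graphs of functions $u,u'$ over this plane. By \eqref{two},
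\begin{equation}\label{uniq}
|d(u-u')|\le f\,|u-u'|\quad\text{a.e.},\qquad f:=C\big(g(\cdot,u)+g(\cdot,u')\big)\in L^p .
\end{equation}
Since $u(x_0)=u'(x_0)$, Morrey's inequality on $B(x_0,r)$ gives
\[
\sup|u-u'|\le Cr^{1-k/p}\|f\|_{L^p}\sup|u-u'| .
\]
So $u=u'$ on this ball for small $r$, which proves $ii)$.

If $p>n$, we use a one-sided inequality, as Caravenna and Crippa \cite{CC} do for integral curves. Fix $t\in(n,p)$ and set
\[
\tilde g(y):=C\sup_{0<r<r_y}\Big(\fint_{B(y,r)}|\nabla P|^t\Big)^{1/t}.
\]
Then $\tilde g\in L^p_\loc$, and Morrey's inequality gives $|P(y)-P(y')|\le|y-y'|\,\tilde g(y)$ locally. The first step applies with $\tilde g$ in place of $g$. So almost every point lies on an integral manifold $S$ with $\tilde g\in L^p(S)$. Any other integral manifold through this point has the same tangent plane there, since $P$ is continuous. Then \eqref{uniq} holds with $f=C\tilde g(\cdot,u)$, and $iii)$ follows. \hfill$\Box$

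\subsection{Integrability of continuous plane fields}

\begin{Thm}\label{thm.osg}
Let $\mu$ be a modulus such that $\mu(s)=O(s^\alpha)$ for some $\alpha\in(1/2,1)$, and
\begin{equation}\label{osgood}
\int_0^1\frac{ds}{\mu(s)}=\infty .
\end{equation}
Let $P\in C^\mu_\loc(\Omega)$ be an involutive plane field. Then every point of $\Omega$ lies on a locally unique integral manifold, and these manifolds form a continuous foliation.
\end{Thm}

\begin{Rem}
The H\"older bound is the one under which involutivity was defined. The theorem covers, for instance, the modulus $s\ln(1/s)\ln\ln(1/s)$ and all its analogues with more iterated logarithms.
\end{Rem}

\noindent{\bf Proof of Theorem~\ref{thm.osg}.}
We use a rigid motion, a dilation and a cut-off, and we multiply $\mu$ by a constant. We may then assume that the slope $A$ is bounded in $\RR^n$, that $|A(y)-A(y')|\le\mu(|y-y'|)$, that $L\ge1$ on $(0,1]$, and that $F(A_\ep)\to0$ in the sense of distributions in $B_3$. We have $|A_\ep-A|\le\mu(\ep)$ and $|\nabla A_\ep|\le CL(\ep)$. For $0<s\le1$ set
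\[
\beta:=\frac1{2\alpha-1},\qquad L_*(s):=L(s^\beta)\ge L(s),\qquad\Gamma(s):=\int_s^1\frac{d\sigma}{\sigma L_*(\sigma)} .
\]
The function $L_*$ is non-increasing. By \eqref{osgood} and a change of variable, $\Gamma(s)\to\infty$ as $s\to0$.

\step{First}{The mollified field is almost involutive.}
We prove, by a dyadic decomposition of the kind used for Young integrals, that
\begin{equation}\label{curv}
|F(A_\ep)|\le C\ep\,L_*(\ep)^2\quad\text{in }\overline B_2,\qquad0<\ep\le1/2 .
\end{equation}
Let $Q(U,V)_{ij}:=(U_i\cdot\nabla_z)V_j-(U_j\cdot\nabla_z)V_i$. Fix $y\in\overline B_2$, and put $\ep_l:=2^{-l}\ep$, $A^l:=A_{\ep_l}$, $c:=A_\ep(y)$ and $\varphi:=\rho_\ep(y-\cdot)$. Integrate against $\varphi$ the identity
\[
F(A^l)=dA^l+Q(c,A^l)+Q(A^l-c,A^l),
\]
and let $l\to\infty$. The left-hand side tends to $0$. The first two terms on the right are linear in $A^l$ with constant coefficients, and their contribution tends to $F(A_\ep)(y)$. Therefore
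\[
F(A_\ep)(y)=-\lim_{l\to\infty}I_l,\qquad I_l:=\int\varphi\,Q(A^l-c,A^l).
\]
On the support of $\varphi$ we have $|A^l-c|\le3\mu(\ep)$, so $|I_0|\le C\mu(\ep)L(\ep)$. Next,
\[
I_{l+1}-I_l=\int\varphi\,Q(A^{l+1}-A^l,A^{l+1})+\int\varphi\,Q(A^l-c,A^{l+1}-A^l).
\]
We integrate by parts in the last term and use $\|\nabla\varphi\|_{L^1}\le C/\ep$. This gives
\[
|I_{l+1}-I_l|\le C\mu(\ep_l)\big(L(\ep_l)+L(\ep)\big)\le C\ep_lL(\ep_l)^2 .
\]
The terms with $\ep_l\ge\ep^\beta$ add up to at most $C\ep L_*(\ep)^2$. The others are $O(\ep_l^{2\alpha-1})$, and add up to $O(\ep)$. This proves \eqref{curv}.

\step{Second}{The defect of one cell.}
Let $V$ bound the vector fields $(e_i,A_i)$. The distance $\Delta$ between two integral curves of one of these fields satisfies $|\Delta'|\le\Delta L_*(\Delta)$ while $\Delta\le1$. Hence integral curves are unique, they define a continuous flow $X^i_t$, and
\begin{equation}\label{prop}
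\big|\Gamma(\Delta(t))-\Gamma(\Delta(0))\big|\le|t|\qquad\text{as long as }0<\Delta\le1 .
\end{equation}
Denote two of these flows by $X_s$ and $Y_t$. For $0<r\le r_0:=1/(8V)$ define
\[
e(r):=\max\big\{|X_sY_ty-Y_tX_sy|:\ |s|,|t|\le r,\ |y|\le2-2Vr\big\}\le4Vr\le\tfrac12 .
\]
Let $X^\ep,Y^\ep$ be the flows of the mollified fields, and assume that $rL_*(\ep)\le1$. By Gronwall's lemma, replacing $X,Y$ with $X^\ep,Y^\ep$ changes the compositions above by at most $Cr\mu(\ep)$. The bracket of the mollified fields is $(0,F_{ij}(A_\ep))$, and the differentials of their flows are bounded for times at most $r$. So the classical commutator estimate gives
\[
|X^\ep_sY^\ep_ty-Y^\ep_tX^\ep_sy|\le Cr^2\sup_{\overline B_2}|F(A_\ep)| .
\]
Together with \eqref{curv}, this yields $e(r)\le C\,rL_*(\ep)\,\ep$. If $e(r)>0$, take $\ep=e(r)$. Either $rL_*(\ep)>1$, or $1\le CrL_*(\ep)$. In both cases
\begin{equation}\label{cell}
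e(r)>0\quad\Longrightarrow\quad\frac1{L_*(e(r))}\le Cr .
\end{equation}

\step{Third}{Switching the flows on a grid.}
Let $2r\le r_0$, $|s|,|t|\le r$ and $|y|\le2-4Vr$. Writing $X,Y$ for $X_s,Y_t$, we cross a $2\times2$ grid in four switchings:
\[
XXYYy\ \to\ XYXYy\ \to\ YXXYy\ \to\ YXYXy\ \to\ YYXXy .
\]
Each switching is made at a point of norm at most $2-2Vr$. It creates an error of at most $e(r)$, which is then carried by the flows for a time at most $2r$. One of the four final errors is at least a quarter of the total. So if $e(2r)>0$, then $e(r)>0$, and by \eqref{prop} and \eqref{cell},
\[
\Gamma\big(e(r)\big)\le\Gamma\Big(\frac{e(2r)}4\Big)+2r\le\Gamma\big(e(2r)\big)+\frac{\ln4}{L_*(e(2r))}+2r\le\Gamma\big(e(2r)\big)+Cr .
\]
If $e(r_0)>0$, summing these inequalities shows that $\Gamma(e(2^{-l}r_0))$ is bounded in $l$. This is impossible, since $e(r)\to0$. Hence $e(r_0)=0$, and the flows commute near the origin.

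For small $x$ and $\zeta$, define $u$ by $(x,u(x,\zeta)):=X^1_{x_1}\cdots X^k_{x_k}(0,\zeta)$. Moving $X^i_{x_i}$ to the left shows that $\partial_iu=A_i(x,u)$. So $u(\cdot,\zeta)$ is a $C^1$ solution of \eqref{pfaff}. The map $(x,\zeta)\mapsto(x,u(x,\zeta))$ is a local homeomorphism, whose inverse is obtained by reversing the flows. Finally, any solution of \eqref{pfaff} is determined near a point by its value there, because the integral curves of the fields $(e_i,A_i)$ are unique. \hfill$\Box$

\section{Counter-examples}\label{s.cex}

It is enough to treat $m=1$. For larger $m$ one uses the slope $(A(x,z_1),0,\dots,0)$. When $m=1$, we have $F(A)=dA+A\wedge\partial_zA$.

In the whole section $\mu$ is a modulus such that
\begin{equation}\label{nonosg}
\int_0^1\frac{ds}{\mu(s)}<\infty .
\end{equation}
The function $s(2+|\ln s|)^2$ on $[0,1]$, extended by a constant, is such a modulus. The minimum of two such moduli is another one. We may therefore assume that
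\begin{equation}\label{Llog}
L(s)\le(2+|\ln s|)^2\qquad\text{for }0<s\le1 .
\end{equation}
Note also that \eqref{nonosg} forces $L(s)\to\infty$ as $s\to0$.

\subsection{A dislocation which satisfies Frobenius' condition}

We prescribe the spacing $h=e^w$ of the leaves. We let it vanish on a sphere of codimension two in $\RR^k$, around which the leaves wind.

\begin{Def}
Let $U\subset\RR^k$ be an open ball. An \emph{admissible pair} in $U$ consists of a function $0<h\le1$ and a closed one-form $\vartheta$, both smooth outside a $(k-2)$-sphere $\Sigma\subset U$ (two points if $k=2$), with the following properties. Outside a compact subset of $U$, $h=1$ and $\vartheta=0$. The form $\vartheta$ is not exact in $U\setminus\Sigma$. Finally, with $\Lambda:=|\nabla\ln h|+|\vartheta|$,
\begin{equation}\label{adm}
\lim_{x\to\Sigma}h=\lim_{x\to\Sigma}\frac{\Lambda}{L(h)}=0,\qquad\sup\ h\,\big(\Lambda^2+|\nabla^2\ln h|+|\nabla\vartheta|\big)<\infty .
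\end{equation}
\end{Def}

By \eqref{Llog} and \eqref{adm}, for every finite $p$ the function $h\Lambda^p$ is bounded and tends to $0$ at $\Sigma$.

\begin{Lem}\label{lem.pair}
For every ball $U$ and every $\eta>0$, there is an admissible pair in $U$ such that $\int h\Lambda^k\,dx\le\eta$.
\end{Lem}

\begin{proof}
We first choose a profile. For $t\ge0$ let $\ell_0(t):=L(e^{-t})$ and $J(t):=\int_t^\infty ds/\ell_0(s)$, which is finite by \eqref{nonosg}. The function $\ln\ell_0$ is $1$-Lipschitz. Hence $J\ge1/(e\ell_0)$, and $\ln J$ is Lipschitz too. Moreover $\int_0^\infty dt/(\ell_0\sqrt J)=2\sqrt{J(0)}$. Mollifying the logarithm of $\ell_0\sqrt J$, we obtain a smooth positive function $\ell$ on $[1,\infty)$ with
\[
|\ell'|\le C\ell,\qquad\int_1^\infty\frac{dt}{\ell(t)}<\infty,\qquad\ell(t)=o\big(L(e^{-t})\big)\ \text{ as }t\to\infty .
\]
For small $r>0$ define $\tau(r)$ by $\int_{\tau(r)}^\infty dt/\ell(t)=r$. Then $\tau(r)\to\infty$ as $r\to0$, and
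\begin{equation}\label{tau}
\tau'=-\ell(\tau),\qquad|\tau''|\le C\ell(\tau)^2,\qquad1/r\le C\ell(\tau(r)).
\end{equation}
The last inequality comes from $r\ge\int_\tau^{\tau+1}dt/\ell(t)$.

Next we build a pair $(h_*,\vartheta_*)$ in the unit ball $B$. Write $x=(x',x_k)$ and
\[
f(x):=|x'|^2-\tfrac14+ix_k,\qquad\Sigma:=\{f=0\},\qquad\Sigma^+:=\{x_k=0,\ |x'|\le\tfrac12\}.
\]
Let $\chi\in C^\infty_c(B)$ be equal to $1$ near $\Sigma^+$. Outside $\Sigma^+$ set $\vartheta_*:=d(\chi\arg f)$, with $\arg f\in(-\pi,\pi)$. Near $\Sigma^+$ this form is ${\rm Im}(df/f)$. So it extends to a smooth closed form outside $\Sigma$, whose period on a small loop around $\Sigma$ is $\pm2\pi$.

Set $h_*:=\exp(-\chi_1\tau(|f|))$, where $0\le\chi_1\le1$ is a cut-off equal to $1$ near $\Sigma$ and supported close to $\Sigma$. Near $\Sigma$ we have $|\vartheta_*|\le C/|f|$ and $|\nabla\vartheta_*|\le C/|f|^2$. So \eqref{tau} gives, with $t=-\ln h_*$,
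\[
\Lambda_*\le C\ell(t),\qquad|\nabla^2\ln h_*|+|\nabla\vartheta_*|\le C\ell(t)^2 .
\]
In view of \eqref{Llog}, this proves \eqref{adm}. Let $I_*:=\int h_*\Lambda_*^k\,dx<\infty$.

Finally we make the integral small. Let $0<\ep<1$. Since $k\ge2$, a point has zero $k$-capacity. Hence there is a smooth function $v$ with $\ep\le v\le1$ and $\int|\nabla v|^k\le\ep^k$, equal to $1$ outside a compact subset of $U$, and equal to $\ep$ on a small ball $U'\subset U$. Let $\Theta$ be the homothety of $U'$ onto $B$, and put
\[
h:=v^k\,(h_*\circ\Theta),\qquad\vartheta:=\Theta^*\vartheta_* .
\]
This pair is admissible, because $L$ is non-increasing. The integral $I_*$ is invariant under homotheties, so
\[
\int h\Lambda^k\,dx=k^k\int|\nabla v|^k\,dx+\ep^kI_*\le(k^k+I_*)\,\ep^k .\qedhere
\]
\end{proof}

Fix $a,b\in C^\infty_c(-\frac12,\frac12)$ such that $a(\zeta)=\zeta$ for $|\zeta|\le\frac13$, $b>0$ for $|\zeta|<\frac13$, and $b=0$ elsewhere. With an admissible pair we associate the slope
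\begin{equation}\label{block}
E(x,z):=a\Big(\frac z{h(x)}\Big)\,dh+h(x)\,b\Big(\frac z{h(x)}\Big)\,\vartheta,
\end{equation}
extended by $0$ on $\Sigma\times\RR$. It vanishes for $|z|\ge h(x)/2$, and for $x$ outside a compact subset of $U$.

\begin{Lem}\label{lem.block}
The slope $E$ is continuous, Lipschitz in $x$ uniformly in $z$, and belongs to $W^{1,p}(\RR^{k+1})$ for every finite $p$. Outside $\Sigma\times\RR$ it is smooth and satisfies
\begin{equation}\label{Ebd}
F(E)=0,\qquad|E|\le Ch\Lambda,\qquad|\partial_zE|\le C\Lambda,
\end{equation}
where $C$ depends only on $a$ and $b$. There is no $u\in C^1(U)$ which solves $du=E(x,u)$ on $\{|u|<\frac12\}$ and satisfies $|u|<h/3$ at some point of $U\setminus\Sigma$.
\end{Lem}

\begin{proof}
With $\zeta=z/h$, and since $d\vartheta=0$, we have
\[
dE=(b-\zeta b')\,dh\wedge\vartheta,\qquad E\wedge\partial_zE=(ab'-a'b)\,dh\wedge\vartheta .
\]
The sum vanishes, because $a(\zeta)=\zeta$ on the support of $b$. The two bounds in \eqref{Ebd} are immediate, and the first one gives the continuity of $E$. Differentiating \eqref{block}, we get
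\[
|\nabla_xE|\le Ch\,\big(\Lambda^2+|\nabla^2\ln h|+|\nabla\vartheta|\big),
\]
which is bounded by \eqref{adm}. Moreover $\int|\partial_zE|^p\,dx\,dz\le C^p\int h\Lambda^p\,dx<\infty$. As $\Sigma\times\RR$ has codimension two, the Lipschitz and Sobolev properties follow.

Suppose that $u$ exists, and set $\zeta:=u/h$ on the connected set $U\setminus\Sigma$. Wherever $|\zeta|<\frac13$, the equation reads $d\zeta=b(\zeta)\,\vartheta$. Along a smooth path this is an ordinary differential equation for which $\pm\frac13$ are equilibria, so they are never reached. Thus $|\zeta|<\frac13$ in the whole of $U\setminus\Sigma$. But then $\vartheta=d\int_0^\zeta ds/b(s)$ is exact, a contradiction.
\end{proof}

\subsection{Example of an exceptional point for all finite exponents}

\begin{Pro}\label{pro.point}
There is a continuous involutive plane field on $\RR^n$, of class $W^{1,p}_\loc$ for every finite $p$, which has no integral manifold through the origin.
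\end{Pro}

\begin{proof}
Let $E$ be associated with an admissible pair in $B$. For $l\ge1$ put $x_l:=2^{-l}e_1$, $r_l:=2^{-l-2}$ and $\kappa_l:=e^{-1/r_l}$, and set
\[
A(x,z):=\sum_{l\ge1}\frac{\kappa_l}{r_l}\,E\Big(\frac{x-x_l}{r_l},\frac z{\kappa_l}\Big).
\]
The closed balls $\overline B(x_l,r_l)$ are disjoint, and each term satisfies \eqref{frob}. The $l$-th term is $O(\kappa_l/r_l)$, and the $p$-th power of the $L^p$ norm of its gradient is $O(r_l^{k-p}\kappa_l)$. So the series converges uniformly and in every $W^{1,p}$, and $F(A)=0$ almost everywhere.

Suppose that $u$ solves \eqref{pfaff} in $\{|x|<\frac23\,2^{-i}\}$ for some $i$, with $u(0)=0$. Remove from this ball the origin and the closed balls $\overline B(x_l,r_l)$, $l>i$. The remaining open set is connected, and $du=0$ there. Hence $u=0$ on it, and on the spheres $\partial B(x_l,r_l)$. After rescaling, this contradicts Lemma~\ref{lem.block}.
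\end{proof}

\subsection{Example of nowhere integrability under Frobenius' condition}

\begin{Thm}\label{thm.cex}
Let $2\le k<n$, and let $\mu$ be any modulus satisfying \eqref{nonosg}. There is an involutive field of $k$-planes on $\RR^n$, of class $C^\mu\cap W^{1,k}_\loc$ and of class $C^{0,\alpha}$ for every $\alpha<1$, which has no integral manifold. It can be chosen arbitrarily close to a constant field in $C^\mu$.
\end{Thm}

\begin{Rem}
For $k=2$, the fields $(e_1,A_1)$ and $(e_2,A_2)$ are bounded, H\"older continuous and of class $W^{1,2}_\loc$. Their bracket vanishes, and yet no surface is tangent to both. So the bound on the divergence in \cite{BT} is essential. For $n=3$, the field $j=(-A_1,-A_2,1)$ satisfies $j\cdot\curl j=-F_{12}(A)=0$. On no open set is it of the form $\sigma\nabla v$ with $\sigma>0$ and $v\in C^1$, since the level sets of $v$ would be integral surfaces. Thus the local criterion for realizability used in \cite{BM} fails at this regularity.
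\end{Rem}

\noindent{\bf Proof of Theorem~\ref{thm.cex}.}
We work in the Banach space of the slopes which are $1$-periodic in $z$ and have a finite norm
\[
\|A\|:=\sup|A|+\sup_{y\ne y'}\frac{|A(y)-A(y')|}{\mu(|y-y'|)}+\|\nabla A\|_{L^k(\RR^k\times(0,1))} .
\]
By \eqref{Llog}, its elements are H\"older continuous of every order less than $1$. Let $\mathcal A$ be the set of those which are smooth and satisfy \eqref{frob} outside $\Sigma\times\RR$, for some finite union $\Sigma$ of $(k-2)$-spheres. It contains $0$. Its closure $\overline{\mathcal A}$ is a complete metric space. Every element of $\overline{\mathcal A}$ satisfies \eqref{frob} almost everywhere, since convergence in norm implies uniform convergence and convergence of the gradients in $L^k_\loc$.

\step{First}{A small obstacle to all the leaves.}
Let $V\subset\RR^k$ be an open ball. We show that there are slopes $W\in\mathcal A$ of arbitrarily small norm, vanishing for $x$ outside a compact subset of $V$, such that $du=W(x,u)$ has no solution in $V$.

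Let $E$ be associated with a pair given by Lemma~\ref{lem.pair}. For an integer $N\ge1$ set
\[
E_N(x,z):=\frac1N\sum_{l\in\ZZ}E(x,Nz-l).
\]
The terms have disjoint supports, so $E_N\in\mathcal A$. By Lemma~\ref{lem.block}, $E_N$ and $\nabla_xE_N$ are uniformly $O(1/N)$. For fixed $x$, $\partial_zE_N$ is bounded by $C\Lambda$, and it vanishes except on a proportion at most $h$ of the values of $z$. Hence
\[
\|\partial_zE_N\|_{L^k(\RR^k\times(0,1))}^k\le C\int h\Lambda^k\,dx\le C\eta,
\]
with $C$ depending only on $a,b,k$.

The monotonicity of $\mu$ and $L$ gives $\min(s,s')\le\mu(s)/L(s')$ for all $s,s'>0$. So, by \eqref{Ebd},
\[
|E_N(x,z)-E_N(x,z')|\le C\Lambda\min\Big(|z-z'|,\frac hN\Big)\le C\,\frac{\Lambda(x)}{L(h(x)/N)}\,\mu(|z-z'|).
\]
The last quotient tends to $0$ uniformly in $x$ as $N\to\infty$. Near $\Sigma$ this follows from $L(h/N)\ge L(h)$ and \eqref{adm}. Away from $\Sigma$, $\Lambda$ is bounded and $L(h/N)\ge L(1/N)\to\infty$. Altogether,
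\[
\limsup_{N\to\infty}\|E_N\|\le C\eta^{1/k}.
\]

Carry out this construction in two balls $U^1,U^2$ with disjoint closures contained in $V$, and set
\[
W(x,z):=E^1_N(x,z)+E^2_N\Big(x,z+\frac1{2N}\Big).
\]
The norm of $W$ is as small as we wish. A solution $u$ in $V$ would be equal to a constant $c$ on the connected set $V\setminus(U^1\cup U^2)$. One of the numbers $Nc$ and $Nc+\frac12$ lies within $\frac14$ of an integer $l$. Then $Nu-l$ in $U^1$, or $Nu+\frac12-l$ in $U^2$, contradicts Lemma~\ref{lem.block}.

\step{Second}{Insertion of the obstacle in a given field.}
For an open ball $V$, let $\mathcal O_V$ be the set of $A\in\overline{\mathcal A}$ for which \eqref{pfaff} has no solution in $V$. We show that $\mathcal O_V$ is dense in $\overline{\mathcal A}$.

Let $A\in\mathcal A$. Choose a ball $V'$ whose closure lies in $V$ and avoids the singular spheres of $A$. Over a neighbourhood of $\overline{V'}$, the slope $A$ is smooth, bounded and involutive. The classical Frobenius theorem gives there a smooth function $\psi(x,z)$ with
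\[
d\psi+\partial_z\psi\,A=0,\qquad\partial_z\psi>0,\qquad\psi(x,z+1)=\psi(x,z)+1,
\]
namely the height at which the leaf through $(x,z)$ passes above the centre of $V'$. Take an obstacle $W$ in $V'$, and set
\[
A'(x,z):=A(x,z)+\frac{W\big(x,\psi(x,z)\big)}{\partial_z\psi(x,z)},
\]
with $A'=A$ for $x\notin V'$. The diffeomorphism $(x,z)\mapsto(x,\psi(x,z))$ of $V'\times\RR$ carries the planes of slope $A'$ to those of slope $W$. Hence $A'\in\mathcal A$, and \eqref{pfaff} for $A'$ has no solution in $V'$. So $A'\in\mathcal O_V$.

Since $\mu(Cs)\le C\mu(s)$ for $C\ge1$, we have $\|A'-A\|\le C\|W\|$, with a constant depending on $\psi$, $V'$ and $\mu$ but not on $W$. The first step now gives the density of $\mathcal O_V$.

\step{Third}{Conclusion.}
The set $\mathcal O_V$ is open in $\overline{\mathcal A}$. Indeed, let $A^l\to A$, and let $u^l$ solve $du^l=A^l(x,u^l)$ in $V$. By periodicity we may assume that the value of $u^l$ at the centre of $V$ lies in $[0,1]$. The functions $u^l$ are uniformly Lipschitz, so a subsequence converges uniformly. The gradients then converge uniformly as well, and the limit solves $du=A(x,u)$ in $V$.

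By Baire's theorem, the intersection of the sets $\mathcal O_V$ over the balls with rational centre and radius is dense in $\overline{\mathcal A}$. In particular it contains slopes of arbitrarily small norm. The plane field of such a slope has the stated regularity and is involutive. Any integral manifold would contain the graph of a solution of \eqref{pfaff} over one of these balls, so there is none. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AF}{\sc E.~Acerbi \& N.~Fusco}: ``Semicontinuity problems in the calculus of variations'', {\em Arch. Rational Mech. Anal.}, {\bf 86} (1984), 125--145.

\bibitem{BT}{\sc S.~Bianchini \& L.~Talamini}: ``Rough vector fields with vanishing Lie brackets'', arXiv:2611.24175 (2026).

\bibitem{BM}{\sc M.~Briane \& G.W.~Milton}: ``Isotropic realizability of current fields in $\RR^3$'', {\em SIAM J. Appl. Dyn. Syst.}, {\bf 14} (2015), 1165--1188.

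\bibitem{CC}{\sc L.~Caravenna \& G.~Crippa}: ``A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation'', {\em Comm. Partial Differential Equations}, {\bf 46} (2021), 1488--1520.

\bibitem{CT}{\sc M.~Colombo \& R.~Tione}: ``On the commutativity of flows of rough vector fields'', arXiv:2011.08133 (2020).

\bibitem{CD}{\sc G.~Crippa \& C.~De Lellis}: ``Estimates and regularity results for the DiPerna--Lions flow'', {\em J. Reine Angew. Math.}, {\bf 616} (2008), 15--46.

\bibitem{DL}{\sc R.J.~DiPerna \& P.-L.~Lions}: ``Ordinary differential equations, transport theory and Sobolev spaces'', {\em Invent. Math.}, {\bf 98} (1989), 511--547.

\bibitem{Haj}{\sc P.~Haj\l asz}: ``Sobolev spaces on an arbitrary metric space'', {\em Potential Anal.}, {\bf 5} (1996), 403--415.

\bibitem{Har}{\sc P.~Hartman}: {\em Ordinary Differential Equations}, Wiley, New York 1964, Chapter~VI.

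\bibitem{IL}{\sc T.~Iwaniec \& A.~Lutoborski}: ``Integral estimates for null Lagrangians'', {\em Arch. Rational Mech. Anal.}, {\bf 125} (1993), 25--79.

\bibitem{LTW}{\sc S.~Luzzatto, S.~T\"ureli \& K.~War}: ``Integrability of continuous bundles'', {\em J. Reine Angew. Math.}, {\bf 752} (2019), 229--264.

\bibitem{Mar}{\sc S.~Mardare}: ``On systems of first order linear partial differential equations with $L^p$ coefficients'', {\em Adv. Differential Equations}, {\bf 12} (2007), 301--360.

\bibitem{Nel}{\sc E.~Nelson}: ``Analytic vectors'', {\em Ann. of Math.}, {\bf 70} (1959), 572--615.

\bibitem{Ram}{\sc F.~Rampazzo}: ``Frobenius-type theorems for Lipschitz distributions'', {\em J. Differential Equations}, {\bf 243} (2007), 270--300.

\bibitem{RZ}{\sc A.~Rebucci \& M.~Zizza}: ``Geometric interpretation of the vanishing Lie bracket for two-dimensional rough vector fields'', arXiv:2406.02340 (2024).

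\bibitem{RST}{\sc C.~Rigoni, E.~Stepanov \& D.~Trevisan}: ``Lie brackets of nonsmooth vector fields and commutation of their flows'', {\em J. London Math. Soc.}, doi:10.1112/jlms.12597, arXiv:2011.07351.

\bibitem{Sim}{\sc S.~Simi\'c}: ``Lipschitz distributions and Anosov flows'', {\em Proc. Amer. Math. Soc.}, {\bf 124} (1996), 1869--1877.

\bibitem{Uhl}{\sc K.~Uhlenbeck}: ``Connections with $L^p$ bounds on curvature'', {\em Commun. Math. Phys.}, {\bf 83} (1982), 31--42.

\bibitem{Yao}{\sc L.~Yao}: ``The Frobenius theorem for log-Lipschitz subbundles'', {\em J. Geom. Anal.}, {\bf 33} (2023).

\end{thebibliography}
\end{document}
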